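\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ba}{\mathbf a}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Supp}{Supp}
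\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\udeg}{udeg}

\begin{document}
\title[The supports of Cohen-Macaulay modules]{On the supports of Cohen-Macaulay modules and the unmixed degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S=\C[[y_1,\ldots,y_5]]$. We construct a prime ideal $P$ of height two such that $V(P)$ is not the support of any finitely generated Cohen-Macaulay $S$-module. The modules are not required to be annihilated by $P$, so the small Cohen-Macaulay conjecture remains false if arbitrary nilpotent thickenings are allowed. More precisely, for any $c>0$ we can choose $P$ so that $\ell(H^2_\fm(M))\ge c\,e(M)$ for every finitely generated module $M$ with support $V(P)$. Both the height and the dimension of $P$ are the least possible. As applications we obtain a smooth surface in $\PP^5$ which supports no arithmetically Cohen-Macaulay sheaf, and a lower bound for the unmixed degree that depends only on the support and the multiplicity.
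\end{abstract}
\maketitle

\section{Introduction}

Throughout this paper, modules over local rings are finitely generated, with the exception of local cohomology modules. We write $\ell(M)$ for the length and $e(M)$ for the multiplicity of $M$. Let $(S,\fm)$ be a complete regular local ring and $P$ a prime ideal of $S$.\\

Hochster's small Cohen-Macaulay conjecture \cite{Ho} predicted a Cohen-Macaulay $S$-module with annihilator $P$. Its main application uses only the support of this module. Indeed, suppose that $V(P)$ and $V(Q)$ have complementary dimensions, meet only at $\fm$, and are the supports of Cohen-Macaulay modules $M$ and $N$. Then $\ell(M\otimes N)$ is a positive multiple of Serre's intersection multiplicity $\chi(S/P,S/Q)$, which is therefore positive. So the form of the conjecture that one needs is the following.\\

\noindent{\bf The support problem.} {\it Is $V(P)$ the support of a Cohen-Macaulay $S$-module? Equivalently, does $S/P^k$ have a maximal Cohen-Macaulay module for some $k\ge1$?}\\

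The answer is yes if $P$ has height at most one, since then $S/P$ is Cohen-Macaulay. It is also yes if $\dim S/P\le2$, by taking the normalization. If $S$ is $F$-finite of characteristic $p$, restriction along a power of the Frobenius map reduces the problem to the case $k=1$. No such reduction is available in characteristic zero.\\

The case $k=1$ has recently been settled in characteristic zero. Anghel \cite{An1,An2} showed that certain Hirzebruch-Kummer surfaces of positive signature carry no Ulrich bundle and no arithmetically Cohen-Macaulay bundle. Chen \cite{Ch} proposed a local version of this obstruction, and a complete local domain without small Cohen-Macaulay modules was given in \cite{OAI}; see the survey \cite{An3}. Anghel and Chindea \cite[Corollary 2.3]{AC} proved that over such domains the length of $H^2_\fm(M)$ is bounded below by a multiple of the rank of $M$.

These proofs apply Bogomolov's inequality on a smooth surface, and they need $PM=0$. A module annihilated only by $P^k$ gives a sheaf on an infinitesimal neighbourhood of the surface. The conormal bundle is negative, so such a sheaf can be stable although the slopes of its layers are far apart, and Bogomolov's inequality is lost. To our knowledge the support problem has remained open in characteristic zero. Our main result solves it, with a bound independent of $k$.

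\begin{theorem}\label{T1}
Let $S=\C[[y_1,\ldots,y_5]]$. For every real number $c>0$ there is a homogeneous prime ideal $P$ of height two such that
$$\ell(H^2_\fm(M))\ \ge\ c\,e(M)$$
for every $S$-module $M$ with $\Supp M=V(P)$. In particular, none of the rings $S/P^k$ has a maximal Cohen-Macaulay module.
\end{theorem}

The length is allowed to be infinite. Theorem \ref{T1} determines all dimensions and heights in which the support problem has a positive answer over $\C$. It also gives examples in mixed characteristic, and a negative answer to the set-theoretic form of the question of Eisenbud, Schreyer and Weyman \cite{ESW} on Ulrich sheaves.

\begin{theorem}\label{T2}
\begin{enumerate}[{\rm(i)}]
\item Let $d,h\ge0$. The set $V(P)$ supports a Cohen-Macaulay module of dimension $d$ for every prime $P$ of height $h$ in $\C[[y_1,\ldots,y_{d+h}]]$ if and only if $d\le2$ or $h\le1$.
\item For every prime number $p$, the support problem has a negative answer for a prime of height two in a complete regular local ring of dimension six and mixed characteristic $(0,p)$.
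\item For every $c>0$ there is a smooth surface $X\subset\PP^5_\C$ such that
$$\sum_{i\in\mathbb Z}h^1(\mathcal E(i))\ge c\deg\mathcal E$$
for every coherent sheaf $\mathcal E$ on $\PP^5$ with set-theoretic support $X$. So no infinitesimal neighbourhood of $X$ carries an arithmetically Cohen-Macaulay sheaf of dimension two, and none carries such an Ulrich sheaf.
\end{enumerate}
\end{theorem}

Cuong and Quy \cite{CQ} measure the failure of the Cohen-Macaulay property by the {\it unmixed degree} $\udeg(M)$, taken here with respect to $\fm$. It satisfies $\udeg(M)\ge e(M)$, with equality exactly for Cohen-Macaulay modules. Using their splitting theorem we show that the support alone can force the ratio of these two numbers to be large.

\begin{theorem}\label{T3}
Let $c$ and $P$ be as in Theorem \ref{T1}. Then $\udeg(M)\ge(1+c)\,e(M)$ for every $S$-module $M$ with $\Supp M=V(P)$.
\end{theorem}

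The idea of the proof is to replace the given thickening by another one, whose conormal bundle is almost nonnegative. We twist the sheaf by all rank one connections $d+\sum w_i\omega_i$ at once, where the $\omega_i$ are closed logarithmic $1$-forms. For generic $w$ this does not increase the first cohomology. Near $w=\infty$ the twisted sheaf is a module over a new thickening, whose conormal bundle is given by the relations among the $\omega_i$. On suitable \'etale covers the negative slopes of this bundle tend to zero, while the thickness of the stable factors stays bounded. Hence Bogomolov's inequality applies to their layers.

Several ingredients come from earlier work. The use of Hirzebruch's surfaces and of the signature is due to Anghel, following an observation of Beauville. Extensions of a module across the exceptional divisor of a cone are used in \cite{Ch,OAI}. The comparison of a window of slopes with its two tails appears in \cite{Ch}, and the counting of ranks in intervals of slopes in \cite{AC}. Our twisting is modelled on generic vanishing \cite{GL}, on the Fourier transform of Laumon and Rothstein \cite{La,Ro}, and on Simpson's degeneration of connections \cite{Si}. No result of \cite{An1,An2,AC,Ch,OAI} is used in the proofs.\\

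The paper is organized as follows. Section 2 introduces the surfaces and their covers. In Section 3 we bound the cohomology of semistable sheaves on them. Section 4 contains the twisting construction (Theorem \ref{twist}), which is the main new step. Theorem \ref{T1} is proved in Section 5, and Theorems \ref{T2} and \ref{T3} in Section 6.

\section{Preliminaries}

We begin with our conventions on slopes.

\begin{notation}
Let $X$ be a smooth connected projective surface over a field of characteristic zero, with ample canonical class $K$. In Sections 2--5 we put $\deg G=c_1(G)\cdot K/K^2$ and $\mu(G)=\deg G/\rk G$ for a coherent sheaf $G$, so that $\mu(K)=1$. Semistability refers to $\mu$. The extreme Harder-Narasimhan slopes of a torsion-free sheaf are denoted by $\mu_{\max}$ and $\mu_{\min}$. On curves we use the ordinary slope. We write $t_+=\max\{t,0\}$.
\end{notation}

\begin{remark}\label{facts}
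We shall use the following results.
\begin{enumerate}[{(i)}]
\item Semistability is preserved by field extensions, by finite pull-backs and by tensor products modulo torsion \cite[Sections 1.3, 3.1 and 3.2]{HL}.
\item Let $G$ be semistable and torsion-free of slope $t$. Bogomolov's inequality \cite[Theorem 3.4.1]{HL}, the Hodge index theorem and the Riemann-Roch formula give
$$\chi(G)\le\rk G\cdot\big(\chi(\cO_X)+\tfrac12t(t-1)K^2\big).$$
\item (Grauert-M\"ulich theorem, \cite[Section 3.1]{HL}) Let $L$ be very ample and numerically proportional to $K$, and let $G$ be semistable and torsion-free. On a general curve in $|L|$, consecutive Harder-Narasimhan slopes of $G$ differ by at most $L^2$.
\item (\cite[Theorem 1.2]{Bu}) Let $L$ be a line bundle of degree $2g$ on a curve of genus $g\ge2$. Then the kernel of the surjection $H^0(L)\otimes\cO\to L$ is semistable of slope $-2$.
\end{enumerate}
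\end{remark}

Let $Z=\overline M_{0,5}$ be the del Pezzo surface of degree five. Its ten lines have sum $-2K_Z$. It has five conic bundles $Z\to\PP^1$, whose fibre classes $F_i$ also have sum $-2K_Z$. Let $\pi:X_0\to Z$ be the maximal abelian cover of exponent five branched along the ten lines. This is Hirzebruch's surface \cite{Hi}. It is smooth, with $K^2=5625$ and $c_2=1875$.

Each conic bundle lifts to a map $p_i:X_0\to C$, where the Fermat quintic curve $C$ is the maximal abelian cover of exponent five of $\PP^1$ branched at the three singular values. The map $(p_1,\ldots,p_5):X_0\to C^5$ is a closed embedding \cite[Section 5]{BC}. Since these covers are canonical, every element of $\mathrm{Aut}(Z)=\mathfrak S_5$ lifts to $X_0$, and the lifts permute the $p_i$ transitively, up to automorphisms of $C$.

Put $K_i=p_i^*K_C$. The Hurwitz formula gives $K\equiv-\frac35\pi^*K_Z$ and $K_i\equiv\frac25\pi^*F_i$. Together with Noether's formula this yields
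\begin{equation}\label{num}
K\equiv\tfrac34(K_1+\cdots+K_5),\qquad\mu(K_i)=\tfrac4{15},\qquad\chi(\cO)=\tfrac19K^2.
\end{equation}

\begin{lemma}\label{conormal}
The conormal bundle $\cN_0=\ker(\bigoplus K_i\to\Omega^1_{X_0})$ satisfies $\mu_{\min}(\cN_0)\ge0$.
\end{lemma}

\begin{proof}
The classes $K_i$ are nef, $K_i^2=0$, and $K_i\cdot K_j$ has the same value $v$ for all $i\ne j$. By \eqref{num} we have $c_1(\cN_0)\cdot K=\frac{15}4v>0$.

Let $G$ be a proper nonzero term of the Harder-Narasimhan filtration of $\cN_0$. It has rank one or two, and by symmetry $c_1(G)\cdot K_i$ does not depend on $i$. The line bundle $\det G$ has a nonzero map to some $K_i$ or to some $K_i\otimes K_j$. Hence $c_1(G)\cdot K_i\le v$, and $c_1(G)\cdot K\le\frac{15}4v$. Thus $\cN_0/G$ has nonnegative degree.
\end{proof}

\begin{definition}
Let $B\to C$ be a connected finite \'etale cover. A {\it surface over $B$} is a connected component $X$ of $X_0\times_{C^5}B^5$.
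\end{definition}

Such a surface is \'etale over $X_0$ and closed in $B^5$. We keep the notation $p_i$, $K_i$ and $\cN_0$ on $X$. Then \eqref{num} and Lemma \ref{conormal} remain true.

\begin{notation}\label{tower}
Let $X$ be a surface over a curve $B$ of genus $g$. Let $B_N$ be the inverse image of $B$ under multiplication by $N$ on its Jacobian. This is a connected \'etale cover of $B$ with group $(\mathbb Z/N)^{2g}$. We choose a component $X_N$ of $X\times_{B^5}B_N^5$ and denote its degree over $X$ by $d_N$.

Three times a theta divisor restricts to a very ample line bundle of degree $3gN^{2g-2}$ on $B_N$. Its fivefold exterior product restricts to a very ample line bundle $L_N$ on $X_N$. By \eqref{num} we have
$$L_N\equiv\lambda_NK,\qquad\lambda_N=\frac{2g}{(g-1)N^2}\longrightarrow0.$$
\end{notation}

An \'etale cover of $X$ extends uniquely to every nilpotent thickening of $X$. So sheaves on a thickening can be pulled back to $X_N$.

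\begin{lemma}\label{generic}
Let $T$ be a coherent sheaf on a proper $\C$-scheme with reduction $X$, and let $T_N$ be its pull-back to $X_N$. Then $\limsup_N h^1(T_N)/d_N\le h^1(T)$.
\end{lemma}

\begin{proof}
A character $\chi\in(\C^*)^{10g}$ of $\pi_1(B^5)$ gives a local system $\C_\chi$ on $X$. The sheaves $T\otimes\C_\chi$ form a flat analytic family. By Grauert's semicontinuity theorem, $h^1(T\otimes\C_\chi)$ is locally bounded, and it is at most $h^1(T)$ outside a proper analytic subset. This subset meets the compact torus $(S^1)^{10g}$ in a closed set of measure zero.

The components of $X\times_{B^5}B_N^5$ are isomorphic over $X$. So, by GAGA, $h^1(T_N)/d_N$ is the average of $h^1(T\otimes\C_\chi)$ over the characters with $\chi^N=1$. These characters become equidistributed in the compact torus, and the assertion follows.
\end{proof}

\section{The cohomology of semistable sheaves}

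From now on we fix $\varepsilon=10^{-5}$, and we put
$$\alpha(t)=\tfrac12\big(t-\tfrac2{15}\big)_+^2,\qquad\beta(t)=\tfrac12\big(t-\tfrac13\big)\big(\tfrac23-t\big).$$
Choose $\varrho<1$ with $-\log(1-\varrho^2)\ge2/\varepsilon$. We call a curve $B$ of genus $g$ {\it wide} if $g-1\ge2/\varepsilon$ and every uniformization of $B$ by the unit disc is injective on $\{|z|<\varrho\}$. Since surface groups are residually finite, $C$ has a wide \'etale cover. Connected \'etale covers of wide curves are wide.

The next lemma is a mean value estimate of the kind used for limit multiplicities in \cite{DW}.

\begin{lemma}\label{curve}
Let $B$ be a wide curve of genus $g$, and $V$ a vector bundle on $B$ with $\mu_{\max}(V)\le s$. Then
$$h^0(V)\le\rk V\cdot\big((s-g+1)_++\varepsilon(g-1)\big).$$
\end{lemma}

\begin{proof}
We may assume that $V$ is stable. Suppose first that its slope is $a(g-1)$ with $a\le1$. By the Narasimhan-Seshadri theorem \cite{NS}, $V$ has a hermitian metric with constant central curvature. On the unit disc, uniformizing $B$ with a given point $b$ at the origin, a section $v$ of $V$ becomes a holomorphic vector $f$ with $|v|^2=|f|^2(1-|z|^2)^a$.

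Give $B$ the area form $(1-|z|^2)^{-2}dA$, where $dA$ is Lebesgue measure. The total area is $\pi(g-1)$. Since $|f|^2$ is subharmonic,
$$\|v\|_{L^2}^2\ \ge\ |f(0)|^2\int_{|z|<\varrho}\frac{dA}{1-|z|^2}\ \ge\ \frac{2\pi}{\varepsilon}|v(b)|^2.$$
Hence an orthonormal basis $v_i$ of $H^0(V)$ satisfies $\sum|v_i(b)|^2\le\rk V\cdot\varepsilon/2\pi$. Integration gives $h^0(V)\le\rk V\cdot\varepsilon(g-1)/2$.

In general, we twist $V$ down by $\lceil(s-g+1)_+\rceil$ points and use $1\le\varepsilon(g-1)/2$.
\end{proof}

\begin{proposition}\label{BN}
Let $X$ be a surface over a wide curve and let $\rho\ge1$. The following holds for all large $N$. Let $\kk$ be a finitely generated extension of $\C$, and $G$ a semistable torsion-free sheaf on $(X_N)_\kk$ of rank at most $\rho$ and slope $t$. Then, with $K$ the canonical class of $X_N$,
\begin{enumerate}[{\rm(i)}]
\item $-\chi(G)\ge\rk G\cdot K^2\beta(t)$;
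\item $h^0(G)\le\rk G\cdot K^2(\alpha(t)+\varepsilon)$ if $t\le1$, and $h^0(G)=0$ if $t<0$;
\item $h^2(G)\le\rk G\cdot K^2(\alpha(1-t)+\varepsilon)$ if $t\ge0$, and $h^2(G)=0$ if $t>1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Semistability is open and cohomology is generically constant in families. So after spreading out and specializing we may assume $\kk=\C$. Assertion (i) follows from Remark \ref{facts} (ii) and \eqref{num}. Assertion (iii) follows from (ii) by Serre duality. In (ii) the case $t<0$ is clear, so let $0\le t\le1$.

Write $L=L_N$ and $\lambda=\lambda_N$, and let $\Sigma\in|L|$ be general. Put $V_i=(G\otimes L^{-i})|_\Sigma$. By Remark \ref{facts} (iii),
$$\mu_{\max}(V_i)\le(t+\rho\lambda-i\lambda)\lambda K^2.$$
Let $b$ be the degree of $p_1:\Sigma\to B_N$, and $g_N$ the genus of $B_N$. Then $b(g_N-1)=\frac12K_1\cdot\Sigma=\frac2{15}\lambda K^2$. Pull-backs of semistable bundles are semistable, so adjunction gives $\mu_{\max}(p_{1*}V_i)\le\mu_{\max}(V_i)/b$. Applying Lemma \ref{curve} to $p_{1*}V_i$ we get
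$$h^0(V_i)\le\rk G\cdot\lambda K^2\Big(\big(t+\rho\lambda-i\lambda-\tfrac2{15}\big)_++\tfrac2{15}\varepsilon\Big).$$
Since $H^0(G\otimes L^{-i})=0$ for $i>t/\lambda$, we obtain
$$h^0(G)\le\sum_{0\le i\le t/\lambda}h^0(V_i)\le\rk G\cdot K^2\Big(\alpha\big(t+(\rho+1)\lambda\big)+\tfrac2{15}(1+\lambda)\varepsilon\Big).$$
This gives (ii) as soon as $(\rho+1)\lambda\le\varepsilon/2$.
\end{proof}

\section{The twisting of filtered modules}

In this section $X$ is any smooth connected complex projective surface with ample canonical class, $H$ is an ample line bundle, and $\gamma=\mu(H)$. Let $E$ be the zero section of $\Spec_X\bigoplus_{i\ge0}H^i$. The formal completion along $E$ is $(X,\cO)$, where $\cO=\prod_{i\ge0}H^i$. If $x$ is a local generator of $H$, then locally $\cO=\cO_X[[x]]$. A divisor on $X$ is identified with its pull-back to $(X,\cO)$.

\begin{definition}\label{filtered}
A {\it thickening} is a Noetherian formal $\C$-scheme $(X,\cO')$ with a nilpotent ideal $\cI$ and an identification of formal schemes $(X,\cO'/\cI)=(X,\cO)$.

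A {\it filtered module} is a coherent $\cO'$-module with a filtration $\cF=\cF^0\supseteq\cdots\supseteq\cF^k=0$ by coherent submodules, such that $\cI\cF^j\subseteq\cF^{j+1}$, the module $\cG_j=\cF^j/\cF^{j+1}$ has no $x$-torsion, and $G_j=\cG_j/x\cG_j$ is torsion-free on $X$. We call the $G_j$ the {\it layers} and $\sum\rk G_j$ the {\it rank} of $\cF$.

Let $D$ be a reduced divisor on $X$, and let $Y$ be one of $E$, $D$ and $E+D$. We say that $\cF$ is {\it logarithmic along $Y$} if $\cI\cF^j\subseteq z\cF^{j+1}$ for all $j$, where $z\in\cO'$ lifts a local equation of $Y$.
\end{definition}

The element $z$ is a nonzerodivisor on every $\cG_j$. If $\cF$ is logarithmic along $Y$, then $z^{-1}\cI$ acts on $\cF$ and raises the filtration. So another lift of the equation differs from $z$ by an automorphism of each $\cF^j$. Hence neither the condition nor the submodules $z^i\cF^j\subseteq\cF[1/z]$, $i\in\mathbb Z$, depend on the lift. We often use one letter for a function and its lift.

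\begin{lemma}\label{poles}
Let $\cF$ be a filtered module, and $f$ a local equation of $Y=E$ or of $Y=D$. Then
$$\cF'^j=\sum_{i\ge j}f^{-i}\cF^i\subseteq\cF[1/f]$$
defines a filtered module $\cF'\supseteq\cF$ which is logarithmic along $Y$, and $\cF'^j/\cF'^{j+1}=\cG_j(jY)$. If $Y=D$ and $\cF$ is logarithmic along $E$, then $\cF'$ is logarithmic along $E+D$.
\end{lemma}

\begin{proof}
We have $\cI f^{-i}\cF^i\subseteq f\cdot f^{-i-1}\cF^{i+1}$, with an additional factor $x$ in the last case. This proves the logarithmic properties. It also shows, as above, that $\cF'^j$ does not depend on the lift of $f$. Since $\cG_j$ has no $f$-torsion, $f^{-j}\cF^j\cap\cF'^{j+1}=f^{-j}\cF^{j+1}$. This gives the graded pieces.
\end{proof}

The main result of this section is as follows.

\begin{theorem}\label{twist}
Let $D$ be a simple normal crossing divisor on $X$ such that $H$ has a flat connection with logarithmic poles along $D$. Let $\omega_2,\ldots,\omega_q$ be closed global forms which generate $\Omega^1_X(\log D)$. Suppose that the kernel $\cN$ of $\cO_X^{q-1}\to\Omega^1_X(\log D)$ satisfies $\mu_{\min}(\cN)\ge-\delta$, where $\delta\ge0$. Let $\cF$ be a filtered module of rank $r$, logarithmic along $E+D$, and let $n\ge1$ be such that
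$$\mu_{\max}(G_j)\le0\quad\text{and}\quad\mu_{\min}(G_j\otimes H^n)>2\quad\text{for all }j.$$
Put $\rho=nr$ and $\kk=\C(\xi_1,\ldots,\xi_q)$. Then for every $m\ge1$ there are a sheaf $\cA$ of $\kk$-vector spaces on $X$, a filtration $\cA_0\subset\cA_1\subset\cdots\subset\cA_l=\cA$, positive integers $r_i\le\rho$ and numbers $t_1\ge\cdots\ge t_l$ with the following properties.
\begin{enumerate}[{\rm(i)}]
\item $\dim_\kk H^1(\cA)\le m\,h^1(\cF/x^n\cF)+c_0$, where $c_0$ does not depend on $m$.
\item $H^2(\cA_0)=0$. For $i\ge1$, the sheaf $\cA_i/\cA_{i-1}$ is an iterated extension of semistable torsion-free sheaves on $X_\kk$, of total rank $r_i$, whose slopes differ from $t_i$ by at most $\rho^2\delta$.
\item For all $0\le t\le2$ we have $\sum_{t-\gamma<t_i\le t}r_i=mr$.
\end{enumerate}
\end{theorem}

Here a coherent sheaf on $X_\kk$ is regarded as a sheaf of $\cO_X\otimes_\C\kk$-modules on $X$. The rest of the section is devoted to the proof.\\

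\noindent{\bf A new thickening.} Let $z$ be a local equation of $E+D$. Let $\Omega$ be the sheaf of continuous differentials of $\cO$ with logarithmic poles along $E+D$; it is locally free of rank three. Write the connection of $H$ locally as $\nabla x=x\otimes\eta$. Then $\omega_1=dx/x-\eta$ is a closed global section of $\Omega$. The forms $\omega_1,\ldots,\omega_q$ generate $\Omega$, and the kernel of $\cO^q\to\Omega$ is $\cN\otimes\cO$.

Take variables $u=(u_1,\ldots,u_q)$ and define a sheaf of rings
$$\cB=\Big\{b\in\cO[[u]]\ \Big|\ db=\sum_{i=1}^q\frac{\partial b}{\partial u_i}\,\omega_i\Big\},$$
where $d$ acts on the coefficients. Let $\fj$ be the kernel of the map $\cB\to\cO_X$ given by $u=0$ and $x=0$, and put $\fs=\cB\cap x\cO[[u]]$. Both $\cB$ and $\fs$ are stable under the derivations $\partial/\partial u_i$.

\begin{lemma}\label{B}
\begin{enumerate}[{\rm(i)}]
\item Locally $\cB$ is a power series ring over $\cO_X$, and $\fj$ is the ideal of the variables. In particular $(X,\cB/\fj^i)$ is a scheme for all $i\ge1$.
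\item The ideal $\fs$ is locally generated by the product of $x$ and a unit of $\cO[[u]]$. We have $\fs/\fj\fs\cong H$ and $\fj/\fj^2\cong H\oplus\cN$.
\item The vectors $\big(\frac{\partial b}{\partial u_i}(0)\big)_i$, $b\in\cB$, locally generate $\cO[1/z]^q$.
\end{enumerate}
\end{lemma}

\begin{proof}
After renumbering, $\omega_1,\omega_2,\omega_3$ is a local basis of $\Omega$. Let $\theta_1,\theta_2,\theta_3$ be the dual derivations, and write $\omega_i=\sum_ag_{ia}\omega_a$ for $i>3$. Since all $\omega_i$ are closed, the operators $\nabla_a=\theta_a-\sum_{i>3}g_{ia}\,\partial/\partial u_i$ commute. The equation defining $\cB$ reads $\partial b/\partial u_a=\nabla_ab$ for $a=1,2,3$. Therefore setting $u_1=u_2=u_3=0$ gives an isomorphism
$$\cB\cong\cO[[u_4,\ldots,u_q]],$$
with inverse $\exp(\sum u_a\nabla_a)$. This proves (i).

The $\theta_a$ preserve $x\cO$. So $\fs$ corresponds to the ideal $(x)$, and its generator $\exp(\sum u_a\theta_a)x$ is $x$ times a unit. Let $\mathcal J$ be the kernel of the map $\cB\to\cO$ given by $u=0$. Taking linear terms in $u$ maps $\mathcal J/\mathcal J^2$ to $\cN\otimes\cO$, and this is an isomorphism by the local description. Since $\fj/\fj^2=\fs/\fj\fs\oplus\mathcal J/\fj\mathcal J$, we get (ii).

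The submodule generated by the vectors in (iii) contains $\cN\otimes\cO$. Its image in $\Omega$ contains $dg$ for all $g\in\cO$, and these forms generate $\Omega[1/z]$. This proves (iii).
\end{proof}

Put $\cI''=\sum_{i\ge1}z^{-i}\cI^i\subseteq\cO'[1/z]$. This is a nilpotent ideal in the finite $\cO'$-algebra generated by it. It does not depend on the lift $z$, and it acts on $\cF$ with $\cI''\cF^j\subseteq\cF^{j+1}$.

Since $X$ is smooth, the map $\cO'\to\cO$ has continuous $\C$-algebra sections $\sigma$ over small affine open sets. We call them {\it charts}. For $b\in\cO[[u]]$ we denote by $\sigma(b)(u)$ the series obtained by applying $\sigma$ to the coefficients.

\begin{lemma}\label{shift}
For any two charts $\sigma,\tau$ there is a unique $\nu=\nu(\sigma,\tau)\in(\cI'')^{\oplus q}$, defined on their common domain, such that
$$\tau(b)(u)=\sigma(b)(u+\nu)\quad\text{in }\cO'[1/z][[u]]$$
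for all local sections $b$ of $\cB$. For three charts we have $\nu(\sigma,\sigma'')=\nu(\sigma,\sigma')+\nu(\sigma',\sigma'')$.
\end{lemma}

\begin{proof}
Let $\nu'$ be the difference of two solutions. Then $\sigma(b)(\nu')=\sigma(b)(0)$ for all $b$. By Lemma \ref{B} (iii), the ideal of $\cO'[1/z]$ generated by the entries of $\nu'$ equals its square. It is nilpotent, so $\nu'=0$. This proves uniqueness, which implies the last assertion and makes existence a local question.

Choose \'etale coordinates $v_1,v_2$ on $X$ adapted to $D$, and put $v_3=x$. If $v_a=0$ is a component of $E+D$, let $\partial_a=v_a\,\partial/\partial v_a$ and $\epsilon_a=\log(\tau(v_a)/\sigma(v_a))$. Otherwise let $\partial_a=\partial/\partial v_a$ and $\epsilon_a=\tau(v_a)-\sigma(v_a)$. Then $\epsilon_a\in\cI''$, and we have Taylor's formula
$$\tau(g)=\sum_{\ba}\sigma(\partial^\ba g)\,\epsilon^\ba/\ba!\qquad(g\in\cO).$$
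Indeed, both sides are continuous ring homomorphisms which agree on the $v_a$ and modulo nilpotents.

Let $\zeta_1,\zeta_2,\zeta_3$ be variables and put $\omega_{ia}=\langle\omega_i,\partial_a\rangle$. Since $\omega_i$ is closed, there is a series $I_i\in\cO[[\zeta]]$ without constant term such that $\partial I_i/\partial\zeta_a=e^{\zeta\cdot\partial}\omega_{ia}$. For $b\in\cB$, both $e^{\zeta\cdot\partial}b$ and $b(u+I)$ solve the system
$$\frac{\partial\Phi}{\partial\zeta_a}=\sum_i(e^{\zeta\cdot\partial}\omega_{ia})\frac{\partial\Phi}{\partial u_i},\qquad\Phi|_{\zeta=0}=b.$$
So they are equal. Apply $\sigma$ and substitute $\zeta=\epsilon$. We find that $\nu=\sigma(I)(\epsilon)$ is a solution.
\end{proof}

\noindent{\bf The twisted sheaf.} Put $T=\cF/x^n\cF$ and $T^j=\cF^j/x^n\cF^j$. Then $T^j\subseteq T$ and $T^j/T^{j+1}=\cG_j/x^n\cG_j$. Let $w=(w_1,\ldots,w_q)$ be variables. For each chart $\sigma$ take a copy of $T\otimes_\C\C[w]$ on its domain. Glue the copy for $\sigma$ to the copy for $\tau$ by multiplication by $\exp(-w\cdot\nu(\sigma,\tau))$. By Lemma \ref{shift} we obtain a sheaf $\mathcal T$ of $\C[w]$-modules, whose fibre at $w=0$ is $T$.

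Now substitute $w=\xi/\hbar$, where $\hbar$ is one more variable. Since $\cI''$ raises the filtration, the gluing maps preserve
$$\sum_{j\ge0}T^j\otimes\hbar^{-j}\kk[\hbar]\ \subseteq\ T\otimes\kk[\hbar,\hbar^{-1}].$$
So these submodules define a sheaf $\Lambda$ of torsion-free $\kk[\hbar]$-modules. We put
$$\cA=\cA[n]=\Lambda/\hbar^m\Lambda.$$
The same construction with any positive integer $n'$ in place of $n$ defines $\cA[n']$.

\begin{proof}[Proof of Theorem \ref{twist} {\rm(i)}]
The gluing maps are trivial on the graded pieces of the filtration $T^j$. So $\mathcal T$ is an iterated extension of the sheaves $(T^j/T^{j+1})\otimes\C[w]$, and $\Lambda$ is an iterated extension of the sheaves $(T^j/T^{j+1})\otimes\hbar^{-j}\kk[\hbar]$. Hence their cohomology modules are finitely generated, and they are computed by the \v Cech complex of a finite affine cover by charts.

The \v Cech complex of $\mathcal T$ is a bounded complex of flat $\C[w]$-modules. Its fibre at $w=0$ computes the cohomology of $T$, and its base change to $\kk(\hbar)$ computes that of $\Lambda\otimes\kk(\hbar)$. By semicontinuity, $H^1(\Lambda)$ has rank at most $h^1(T)$ over $\kk[\hbar]$. The assertion now follows from the exact sequence
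$$0\to H^1(\Lambda)/\hbar^mH^1(\Lambda)\to H^1(\cA)\to0:_{H^2(\Lambda)}\hbar^m\to0.\qedhere$$
\end{proof}

The ring $\cB$ acts on $\cA$, as we now explain. On a chart $\sigma$ the operators $\hbar\,\partial/\partial\xi_i$ act nilpotently on $\cA$ and commute with $\cO'$. We let $b\in\cB$ act as $\sigma(b)(\hbar\partial_\xi)$. We have
$$e^{-\xi\cdot\nu/\hbar}\circ\hbar\frac{\partial}{\partial\xi_i}\circ e^{\xi\cdot\nu/\hbar}=\hbar\frac{\partial}{\partial\xi_i}+\nu_i.$$
So by Lemma \ref{shift} these actions agree on overlaps. The action of $\cB$ commutes with $\hbar$, but not with $\kk$. For $b\in\cB$ and $f\in\kk$, the Leibniz rule gives the identities of operators
\begin{equation}\label{comm}
b\,f=\sum_\ba\frac{\hbar^{|\ba|}}{\ba!}(\partial_\xi^\ba f)(\partial_u^\ba b),\qquad
f\,b=\sum_\ba\frac{(-\hbar)^{|\ba|}}{\ba!}(\partial_u^\ba b)(\partial_\xi^\ba f).
\end{equation}
In particular $\cB$ and $\kk$ commute on every subquotient killed by $\hbar$.\\

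\noindent{\bf The slopes of the twisted sheaf.} Let $\mathcal C$ be the following category. An object is a sheaf on $X$ with actions of $\cB$ and $\kk[\hbar]$, such that $\hbar$ commutes with $\cB$ and \eqref{comm} holds. It is required to have a finite filtration by invariant subsheaves whose factors are killed by $\fj$ and $\hbar$ and are coherent on $X_\kk$. Morphisms commute with both actions.

Every object is quasi-coherent on one of the schemes $(X,\cB/\fj^i)$, and its subobjects are its invariant quasi-coherent subsheaves. Thus $\mathcal C$ is a Noetherian abelian category. Adding the ranks and degrees of the factors defines additive functions $\rk$ and $\deg$ on $\mathcal C$. They do not depend on the filtration, by passing to common refinements. The degree takes values in a discrete set. It is nonnegative on objects of rank zero, and bounded above on the subobjects of a given object. We call an object {\it pure} if it has no nonzero subobject of rank zero.

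Filtering by the $T^j$, by powers of $\hbar$ and by powers of $x$, we see that $\cA[n]$ belongs to $\mathcal C$. Its factors are the sheaves $(G_j\otimes H^i)_\kk$ with $0\le i<n$, each occurring $m$ times. The kernel of $\hbar$ on $\cA[n]$ is isomorphic to $\Lambda/\hbar\Lambda$, so it has rank $\rho$.

\begin{proof}[Proof of Theorem \ref{twist} {\rm(ii)}]
Let $\cA_0$ be the largest subobject of $\cA$ of rank zero. It is an iterated extension of torsion sheaves on $X_\kk$, so $H^2(\cA_0)=0$. Suppose that $\cA/\cA_{i-1}$ is pure and nonzero. Among its subobjects of maximal slope choose one of least rank, and let $\cA_i/\cA_{i-1}$ be its saturation. Denote its rank by $r_i$ and its slope by $t_i$. We obtain a finite filtration with $t_1\ge\cdots\ge t_l$. Each factor $\cG=\cA_i/\cA_{i-1}$ is pure, and its nonzero subobjects of smaller rank have smaller slope.

We claim that $\hbar\cG=0$. Otherwise the kernel and the image of the nilpotent endomorphism $\hbar$ are both nonzero. Then both have smaller rank, and hence smaller slope, than $\cG$. This contradicts the additivity of the degree. It follows that
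$$r_i\le\rk(\cA_i/\hbar\cA_i)=\rk(0:_{\cA_i}\hbar)\le\rho.$$

Thus $\cG$ is a $\cB\otimes\kk$-module. Put $\cS_a=(0:_\cG\fj^a)/(0:_\cG\fj^{a-1})$ for $a\ge1$. These are coherent sheaves on $X_\kk$. The sheaf $\cS_1$ is a subobject of $\cG$, so it is torsion-free with $\mu_{\max}(\cS_1)\le t_i$. Multiplication gives injections
$$\cS_{a+1}\hookrightarrow\mathcal{H}om(\fj/\fj^2,\cS_a).$$
By Lemma \ref{B} (ii) we have $\mu_{\min}(\fj/\fj^2)\ge-\delta$. Hence all $\cS_a$ are torsion-free, at most $\rho$ of them are nonzero, and $\mu_{\max}(\cS_{a+1})\le\mu_{\max}(\cS_a)+\delta$ by Remark \ref{facts} (i).

So the Harder-Narasimhan factors of the $\cS_a$ have slopes at most $t_i+\rho\delta$. Their total rank is at most $\rho$ and their average slope is $t_i$. Therefore their slopes are at least $t_i-\rho^2\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{twist} {\rm(iii)}]
For an object $\cG$ of $\mathcal C$, let $R(\cG,t)$ be the least rank of a subobject on which $\deg-t\cdot\rk$ attains its maximum. Intersecting subobjects with the $\cA_i$ shows that $R(\cA,t)=\sum_{t_i>t}r_i$.

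Put $\cA^+=\cA[n+1]$. By Lemma \ref{B} (ii), a local generator $s$ of $\fs$ acts on a chart as $\sigma(x)$ composed with an automorphism commuting with $\sigma(x)$. So we have exact sequences
\begin{align*}
&0\to\fs\cA^+\to\cA^+\to\cA[1]\to0,\\
&0\to\fs^n\cA^+\to\cA^+\to\cA\to0,
\end{align*}
and multiplication gives an isomorphism of $\cB$-modules $\fs\otimes_\cB\cA\cong\fs\cA^+$.

Since $\fs$ is invertible, this isomorphism gives a bijection between the quasi-coherent $\cB$-submodules of $\cA$ and those of $\fs\cA^+$. Since all $\partial_u^\ba s$ lie in $\fs$, the identities \eqref{comm} show that the bijection and its inverse preserve invariance under $\kk[\hbar]$. They also show that a subquotient killed by $\fj$ and $\hbar$ corresponds to its tensor product with $H$. So ranks are preserved and slopes are raised by $\gamma$, that is,
$$R(\fs\cA^+,t)=R(\cA,t-\gamma).$$

Let $0\le t\le2$. The object $\cA[1]$ is an iterated extension of the $(G_j)_\kk$. So it is pure and its subobjects have slope at most $t$. Replacing a subobject of $\cA^+$ by its intersection with $\fs\cA^+$ therefore does not decrease $\deg-t\cdot\rk$. Hence $R(\cA^+,t)=R(\fs\cA^+,t)$.

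The object $\fs^n\cA^+$ has rank $mr$ and is an iterated extension of the $(G_j\otimes H^n)_\kk$. So its quotients of positive rank have slope greater than $t$. Adding $\fs^n\cA^+$ to a subobject does not decrease $\deg-t\cdot\rk$, and increases it strictly if the rank goes up. Hence $R(\cA^+,t)=mr+R(\cA,t)$.

Combining the three equalities we get $R(\cA,t-\gamma)-R(\cA,t)=mr$. The proof is complete.
\end{proof}

\section{The lower bound for local cohomology}

In this section $X$ is a surface over a wide curve $B$. We let $H$ be the restriction to $X$ of the fivefold exterior product of a very ample line bundle on $B$, and we assume $\gamma=\mu(H)\le\varepsilon$. By \eqref{num} we have $H\equiv\gamma K$. Notation \ref{tower} provides such pairs $(X,H)$ with $\gamma$ arbitrarily small.

Let $\widehat R$ be the completion of the section ring $R=\bigoplus_{i\ge0}H^0(X,H^i)$ at its vertex. It is a normal domain of dimension three with an isolated singularity. Let $(A,\fm)$ be a complete Noetherian local $\C$-algebra with nilradical $\fp$, such that $A/\fp$ is a subalgebra of finite codimension in $\widehat R$.

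\begin{lemma}\label{lattice}
Let $M$ be an $A$-module with $\Ass M=\{\fp\}$. There are a thickening, a filtered module $\cF$ of rank $\ell(M_\fp)$ which is logarithmic along $E$, and an integer $n\ge1$, such that $\mu_{\max}(G_j)\le-1$ and $\mu_{\min}(G_j\otimes H^n)>2$ for all $j$, and
$$h^1(\cF/x^n\cF)\le\ell(H^2_\fm(M)).$$
\end{lemma}

\begin{proof}
For $a$ large and divisible, $R_{\ge a}\widehat R$ is contained in $A/\fp$, and the blow-up of $R_{\ge a}$ is $\Spec_X\bigoplus H^i$. Let $W$ be the blow-up of $\Spec A$ along the inverse image of $R_{\ge a}\widehat R$. Then $W_{\rm red}$ is the base change of $\Spec_X\bigoplus H^i$ to $\widehat R$, and the completion of $W$ along $E$ is a thickening. The complement of $E$ is $U=\Spec A\setminus\{\fm\}$, and the inclusion $\iota:U\to W$ is affine. We construct $\cF$ on $W$, where Definition \ref{filtered} and Lemma \ref{poles} apply without change, and complete it at the end.

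Put $M^j=M\cap\fp^jM_\fp$. The quotients $M^j/M^{j+1}$ are torsion-free over $A/\fp$, and their ranks add up to $\ell(M_\fp)$. We use the same letters for the associated sheaves on $U$. Choose a coherent subsheaf $\cF\subseteq\iota_*M$ with $\cF|_U=M$. Put $\cF^j=\cF\cap\iota_*M^j$ and $\cG_j=\cF^j/\cF^{j+1}$. Then $\cG_j$ is a subsheaf of $\iota_*(M^j/M^{j+1})$, so it is torsion-free on the regular scheme $W_{\rm red}$.

For $j=0,1,\ldots$ in turn we enlarge $\cF$ as follows. The sheaf
$$\cG_j'=\iota_*(M^j/M^{j+1})\cap\cG_j^{\vee\vee}$$
is coherent. Moreover $\cG_j'/x\cG_j'$ embeds in $\cG_j^{\vee\vee}/x\cG_j^{\vee\vee}$, which is torsion-free on $X$. Since $\iota_*$ is exact, some coherent subsheaf of $\iota_*M^j$ maps onto $\cG_j'$. Adding it to $\cF$ replaces $\cG_j$ by $\cG_j'$ and does not change $\cG_i$ for $i<j$. In the end $\cF$ is a filtered module.

By Lemma \ref{poles} we may assume that $\cF$ is logarithmic along $E$. Then $x^i\cF/x^{i+1}\cF$ is an iterated extension of the $G_j\otimes H^i$. Replacing $\cF$ by $x^{-i}\cF$ for large $i$, and then choosing $n$ large, we obtain the inequalities for the slopes.

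Now $H^0(x^i\cF/x^{i+1}\cF)=0$ for $i<0$. Hence $H^1(W,\cF)$ injects into
$$\varinjlim_iH^1(W,x^{-i}\cF)=H^1(U,M)=H^2_\fm(M).$$
Also $H^2(x^i\cF/x^{i+1}\cF)=0$ for $i\ge n$, so $H^2(W,x^n\cF)=0$ by the theorem on formal functions. Therefore $H^1(W,\cF)$ maps onto $H^1(\cF/x^n\cF)$.
\end{proof}

\begin{theorem}\label{bound}
For every $A$-module $M$ with $\Ass M=\{\fp\}$ we have
$$\ell(H^2_\fm(M))\ \ge\ \frac{H\cdot H}{3000\,\gamma^3}\ \ell(M_\fp).$$
\end{theorem}

\begin{proof}
Take $\cF$ and $n$ as in Lemma \ref{lattice}. Put $r=\ell(M_\fp)$, $\rho=nr$ and $T=\cF/x^n\cF$, and let $k$ be the length of the filtration of $\cF$. These data are now fixed. We pull them back to the covers $X_N$ and let $N$ tend to infinity. This does not change $\gamma$ or the extreme slopes of the layers. Below, $K$ is the canonical class of $X_N$.

\smallskip
{\it Step 1: the logarithmic forms.} On the $i$-th copy of $B_N$ choose two general points $Q_i,Q_i'$, and put $D=\sum_ip_i^*(Q_i+Q_i')$. This is a nef divisor with simple normal crossings. By \eqref{num}, $\delta=\mu(D)$ tends to zero.

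Every line bundle on $B_N$ has a connection with at most a logarithmic pole at $Q_i$, and this connection is flat. So $H$ has a flat connection with logarithmic poles along $D$.

Let $\omega_2,\ldots,\omega_q$ be the pull-backs of bases of the five spaces $H^0(K_{B_N}(Q_i+Q_i'))$. They are closed. Comparing residues along the components of $D$, we get an exact sequence
$$0\to\cN_0\to\bigoplus_ip_i^*K_{B_N}(Q_i+Q_i')\to\Omega^1_{X_N}(\log D)\to0.$$
So our forms generate $\Omega^1_{X_N}(\log D)$, and the bundle $\cN$ of Theorem \ref{twist} is an extension of $\cN_0$ by $\bigoplus p_i^*V_i$, where $V_i$ is the kernel of the evaluation map of $K_{B_N}(Q_i+Q_i')$. By Remark \ref{facts} (iv), $V_i(Q_i+Q_i')$ is semistable of degree zero, hence nef. So $\mu_{\min}(p_i^*V_i)\ge-\delta$. By Lemma \ref{conormal} we conclude that $\mu_{\min}(\cN)\ge-\delta$.

\smallskip
{\it Step 2: the cost of the poles.} Apply Lemma \ref{poles} along $D$ to the pull-back of $\cF$. We get a filtered module $\cF'$, logarithmic along $E+D$, with layers $G_j(jD)$. Put $T'=\cF'/x^n\cF'$. Then $T_N\subseteq T'$, and the quotient is an iterated extension of the sheaves
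$$(G_j\otimes H^a)(iD)|_D,\qquad1\le i\le j<k,\quad0\le a<n.$$
Each $G_j\otimes H^a$ is a quotient of $(H^{-b})^{\oplus b'}$, with $b,b'>0$ independent of $N$. By duality on the reduced curve $D$,
$$h^1\big(\cO_D(iD-bH)\big)=h^0\big(\cO_D(K+bH-(i-1)D)\big)\le(2K+bH)\cdot D.$$
For the inequality, restrict to each component $\Gamma$ of $D$. There the degree is at most $(K+bH)\cdot\Gamma$, and $1\le K\cdot\Gamma$. The right hand side equals $(2+b\gamma)\delta K^2$, which is $o(d_N)$. Together with Lemma \ref{generic} this gives
\begin{equation}\label{upper}
\limsup_Nh^1(T')/d_N\le h^1(T)\le\ell(H^2_\fm(M)).
\end{equation}

\smallskip
{\it Step 3: the count.} Take $N$ so large that $k\delta\le1$, that $\rho^2\delta<\gamma$, and that Proposition \ref{BN} holds for $\rho$. Then Theorem \ref{twist} applies to $\cF'$. For a given $m$, let $\cA''\subseteq\cA'$ be the terms of the filtration of $\cA$ that contain exactly the factors with $t_i>\frac23$ and with $t_i>\frac13$, respectively. Both contain $\cA_0$. The long exact sequences of cohomology give
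$$h^1(\cA)\ \ge\ -\chi(\cA'/\cA'')-h^0(\cA/\cA')-h^2(\cA'').$$
Define
$$\varphi(t)=\begin{cases}-\alpha(t)&\text{if }t\le\frac13,\\ \beta(t)&\text{if }\frac13<t\le\frac23,\\ -\alpha(1-t)&\text{if }t>\frac23.\end{cases}$$
This function vanishes outside $[0,1]$ and has total variation less than $1$. Moreover
$$\int\varphi(t)\,dt=\frac1{324}-\frac2{750}=\frac{17}{40500}.$$

We estimate the three terms factor by factor, using Theorem \ref{twist} (ii) and Proposition \ref{BN}. The slopes that occur in the $i$-th factor differ from $t_i$ by less than $\gamma\le\varepsilon$, and $\alpha$ and $\beta$ have derivatives of absolute value at most $1$ in the relevant ranges. So this factor contributes at least $r_iK^2(\varphi(t_i)-2\varepsilon)$. It contributes nothing unless $-\gamma<t_i\le1+\gamma$.

Cover this range by the intervals $J_a=((a-1)\gamma,a\gamma]$ with $0\le a\le\lceil1/\gamma\rceil+1$. There are at most $2/\gamma$ of them. By Theorem \ref{twist} (iii), each of them carries total rank $mr$. Therefore
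\begin{align*}
h^1(\cA)&\ge mrK^2\sum_a\big(\inf_{J_a}\varphi-2\varepsilon\big)\\
&\ge\frac{mrK^2}{\gamma}\Big(\frac{17}{40500}-\gamma-4\varepsilon\Big)\ \ge\ \frac{mrK^2}{3000\,\gamma}.
\end{align*}
Divide by $m$ and let $m$ tend to infinity. Theorem \ref{twist} (i) gives $h^1(T')\ge rK^2/(3000\gamma)$. Finally $K^2=d_N(H\cdot H)/\gamma^2$, where $H\cdot H$ is computed on $X$. The assertion now follows from \eqref{upper}.
\end{proof}

It remains to pass to five variables.

\begin{proof}[Proof of Theorem \ref{T1}]
Choose $(X,H)$ with $3000\gamma^3c\le1$. Five general sections of $H$ define a finite unramified map $X\to\PP^4$, which is a closed embedding outside finitely many points. Let $P\subset S$ be generated by the homogeneous ideal of the image. It is a prime of height two with $e(S/P)=H\cdot H$. The extension $S/P\subseteq\widehat R$ is finite and unramified on the punctured spectrum. It is an isomorphism outside a closed set $Y\ni\fm$ of dimension at most one.

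Let $\Supp M=V(P)$. Dividing $M$ by its largest submodule of dimension less than three does not change $e(M)$, and replaces $H^2_\fm(M)$ by a quotient. So we may assume $\Ass M=\{P\}$. Then $M$ is a module over $A_0=S/P^{(k)}$ for some $k$. Let $A$ and $M'$ be the modules of sections of $A_0$ and $M$ over $\Spec A_0\setminus Y$. They are finite over $A_0$, because $Y$ has codimension at least two and $P$ is the only associated prime.

The ring $A$ is complete local with a unique minimal prime $\fp$. We have $\Ass_AM'=\{\fp\}$ and $\ell(M'_\fp)=\ell(M_P)$. Since $\dim M'/M\le1$, the map $H^2_\fm(M)\to H^2_\fm(M')$ is surjective. Since $\widehat R$ is normal, $A/\fp\subseteq\widehat R$.

We claim that $\widehat R/(A/\fp)$ has finite length. It suffices to show that $A\to\widehat R$ is surjective at each prime $\mathfrak q\ne\fm$ of $Y$. Let $S'$ be the strict henselization of $S_{\mathfrak q}$. As $\widehat R\otimes S'$ is finite and unramified over $S'$, it equals $\prod S'/P_i$, where the $S'/P_i$ are regular of dimension two. The closed sets $V(P_i)$ meet only at the closed point. So $A_0\otimes S'$ and $\prod S'/P_i^k$ agree on the punctured spectrum of $S'$. The second ring is Cohen-Macaulay of dimension two, and the formation of $A$ commutes with flat base change. Hence $A\otimes S'=\prod S'/P_i^k$, which maps onto $\widehat R\otimes S'$. This proves the claim.

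By Theorem \ref{bound} we now have
$$\ell(H^2_\fm(M))\ge\ell(H^2_\fm(M'))\ge c\,(H\cdot H)\,\ell(M_P)=c\,e(M).$$
A Cohen-Macaulay module of dimension three has $H^2_\fm(M)=0$, so the last assertion follows.
\end{proof}

\section{The unmixed degrees and other applications}

In this section $S$, $c$ and $P$ are as in Theorem \ref{T1}.

\begin{proof}[Proof of Theorem \ref{T2}]
(i) The positive cases were noted in the introduction. Let $d\ge3$ and $h\ge2$. Adjoin to $S$ sets of variables $v$ and $v'$ of sizes $h-2$ and $d-3$, and consider the prime $(P,v)$ of $S[[v,v']]$. Suppose that $M$ is Cohen-Macaulay with support $V(P,v)$. Then $v'$ is a regular sequence on $M$. So $M/v'M$ is a finitely generated Cohen-Macaulay $S$-module with support $V(P)$, a contradiction.

(ii) Identify $\C$ with $\overline{\mathbb Q}_p$ as abstract fields. Then $P$ is generated by forms over a finite extension $L$ of $\mathbb Q_p$. Let $O$ be the valuation ring of $L$. The ideal $P\cap O[y]$ generates a prime $\mathfrak P$ of height two in $O[[y]]$. Suppose that a Cohen-Macaulay module has support $V(\mathfrak P)$. Localize it at $(y)$, complete, and extend scalars from $L[[y]]$ to $S$. We obtain a Cohen-Macaulay module with support $V(P)$, a contradiction.

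(iii) Add a sixth general section of $H$ to the five sections chosen in the proof of Theorem \ref{T1}. They embed $X$ in $\PP^5$. The completion $M$ of $\bigoplus_{i\ge0}H^0(\mathcal E(i))$ is finite over $S$ and has support $V(P)$. Its multiplicity is the projective degree of $\mathcal E$, and $H^2_\fm(M)=\bigoplus_iH^1(\mathcal E(i))$. So the assertion follows from Theorem \ref{T1}.
\end{proof}

We recall what we need from \cite{CQ}. Let $\dim M=3$, and write $U_M(0)$ for the largest submodule of $M$ of smaller dimension. Let $x_1,x_2,x_3$ be a $C$-system of parameters of $M$ in the sense of \cite{CQ}, and put $M_1=M/x_3M$. Then $x_3$ annihilates $H^2_\fm(M)$. The module $U_0(M)=H^0_\fm(M_1/x_2M_1)$ satisfies $\udeg(M)\ge e(M)+\ell(U_0(M))$ by the definition of the unmixed degree. The splitting theorem \cite[Theorem 1.1]{CQ} gives
\begin{equation}\label{split}
U_0(M)\cong H^0_\fm(M_1)\oplus H^1_\fm(M_1/U_{M_1}(0)).
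\end{equation}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $N$ be the kernel of $M\to M_1/U_{M_1}(0)$. Then $x_3M\subseteq N$ and $\dim N/x_3M\le1$. In particular $\Supp N=V(P)$ and $e(N)=e(M)$.

The map $x_3:M\to N$ has a kernel of dimension at most two and a cokernel of dimension at most one. So it induces a surjection $H^2_\fm(M)\to H^2_\fm(N)$. Its composition with $H^2_\fm(N)\to H^2_\fm(M)$ is multiplication by $x_3$, which is zero. Hence $H^2_\fm(N)\to H^2_\fm(M)$ is zero, and the connecting map $H^1_\fm(M/N)\to H^2_\fm(N)$ is surjective. By \eqref{split} and Theorem \ref{T1},
$$\udeg(M)-e(M)\ \ge\ \ell(H^1_\fm(M/N))\ \ge\ \ell(H^2_\fm(N))\ \ge\ c\,e(M).\qedhere$$
\end{proof}

\begin{remark}
Theorem \ref{T1} has no analogue over a perfect field of characteristic $p$. There every three-dimensional graded domain has a graded maximal Cohen-Macaulay module, by the theorem of Hartshorne, Hochster and Peskine-Szpiro (see \cite[Section 2]{An3}). Our proof needs characteristic zero both for the exponential gluing in Section 4 and for the results in Remark \ref{facts}.
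\end{remark}

Our argument relies on the many closed $1$-forms on the covers of $X$, whereas the obstruction of \cite{An2} for sheaves on the reduced surface is purely numerical. We end with the question whether the forms are needed.

\begin{question}
Let $X$ be a smooth complex surface in projective space whose degree is smaller than its signature. Can $X$ be the set-theoretic support of an arithmetically Cohen-Macaulay sheaf?
\end{question}

\end{document}
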